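\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\FI}{\mathcal{FI}}
\newcommand{\X}{\mathcal X}
\newcommand{\En}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\Sh}{\mathcal S}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}

\title[FRI on all transient groups]{Percolation of Finitary Random Interlacements on all transient groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Finitary Random Interlacements (FRI) on a Cayley graph percolate at every intensity, once the fiber length $T$ is large, if and only if the group is transient. This answers a question of Bowen. On every group of at least quintic growth we find the exact asymptotics of the critical intensity as $T\to\infty$. The main tool is a mean-field criterion which uses neither a lace expansion nor Fourier analysis. It also shows that every group of superpolynomial growth has a Cayley graph on which critical site percolation satisfies the triangle condition.
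\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finitary Random Interlacements (FRI) are a Poisson cloud of random walk paths, with intensity $u$ and geometric lengths of mean $T$. Bowen \cite{Bowen} defined them on Cayley graphs in his work on the Gaboriau--Lyons problem. He showed that on a non-amenable group they have infinite clusters when $T$ is large. He then asked whether, on an amenable group, there are infinite clusters for every $u>0$ and all large $T$ (\cite[Question 2]{Bowen}, see also \cite{PYZ}).

Procaccia, Ye and Zhang \cite{PYZ} gave a positive answer for $\mathbb Z^d$, $d\ge3$, and this case is now well understood. The model is not monotone in $T$ \cite{CXZ}, so one studies the critical intensity $u_*(T)$. Cai, Procaccia and Zhang \cite{CPZ} proved that the transition at $u_*(T)$ is sharp and that $u_*$ is continuous. Cai and Zhang \cite{CZ} found its order of decay. Bi, Cai, Li, R\'ath and Zhang \cite{BCLRZ} found its exact asymptotics for $d\ge4$; see \cite{3D} for $d=3$. These works renormalize on boxes of the lattice. No such structure is available on, say, a lamplighter group or a group of intermediate growth.

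In this paper we answer Bowen's question for every finitely generated group. We also show that the branching process prediction for $u_*(T)$ is asymptotically exact on every group of at least quintic growth.

The difficulty is in the amenable groups of superpolynomial growth. Clusters there look locally like supercritical branching processes, but one has neither uniform expansion nor a block structure with which to pass from large clusters to infinite ones. Bernoulli percolation on graphs of large degree $\Delta$ presents the same difficulty. For spread-out graphs of polynomial, superlinear growth one has $p_c\sim1/\Delta$ \cite{Penrose,ST}, and Hartarsky, Severo and Teixeira \cite{HST} recently proved $p_c\le C/\Delta$ for bond percolation on all transitive graphs of superlinear growth.

We get past this by following the two-point function all the way to the critical point. We start from two opposite inequalities of Aizenman--Newman type \cite{AN}. The idea of iterating such a pair of inequalities, in place of the lace expansion \cite{HS}, is due to Duminil-Copin and Panis \cite{DP}; see also \cite{DMPS}. Their arguments are set in $\mathbb Z^d$ and measure the spreading of the two-point function by Euclidean lengths. We measure it instead by its Dirichlet form, and show that this form grows at a definite rate on all functions at once. The only geometric input is then a Nash inequality.

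\subsection{Notations and Preliminaries}

\textbf{Groups and growth:} Let $\Gamma$ be an infinite group with a finite symmetric generating set $S\not\ni e$, and let $D=|S|$. The Cayley graph has edges $\{x,xs\}$, $s\in S$. We write $|x|$ for the word length, $\dist(x,y)=|x^{-1}y|$, and $B_x(r)$ for the ball. By \cite{Gromov,vdDW,Bass} there are two possibilities. Either $\Gamma$ is virtually nilpotent and $|B_e(r)|\asymp r^d$ for an integer $d\ge1$, or $|B_e(r)|$ grows faster than every power of $r$, and then we put $d=\infty$. The group is transient if and only if $d\ge3$ \cite{VSC}. Constants $c,C$ may change from line to line and never depend on $T$.

\textbf{Random walk:} Let $(X_n)$ be the simple random walk, with law $P_x$, transition probabilities $p_n$ and Green function $g=\sum_np_n$. For every finite $d'\le d$, every $r\ge1$ and every summable $F:\Gamma\to\mathbb R$ one has \cite{VSC}
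\begin{gather}
\sup_{x,y}p_n(x,y)\le C(n+1)^{-d'/2},\label{heat}\\
\sum_xF(x)^2\le r\sum_{x,s}\big(F(xs)-F(x)\big)^2+Cr^{-d'/2}\Big(\sum_x|F(x)|\Big)^2.\label{nash}
\end{gather}
For $d<\infty$ we use three standard consequences of the two-sided Gaussian bounds of \cite{HSC}:
\begin{gather}
P_e\big[\max\nolimits_{k\le n}|X_k|\ge r\sqrt n\big]\le Ce^{-cr^2},\label{max}\\
P_x\big[X_k\in B_y(\sqrt T)\big]\ge c\quad\text{if $T$ is large, }\tfrac T2\le k\le T,\ \dist(x,y)\le2\sqrt T,\label{ball}\\
\textstyle\sum_{y\in B_x(r)}g(x,y)\le Cr^2\quad\text{if }d\ge3,\ r\ge1.\label{greenball}
\end{gather}

\textbf{Capacity:} For finite $F\subset\Gamma$ let $\capa(F)=\sum_{x\in F}P_x[X_n\notin F\text{ for all }n\ge1]$. Write $(\cdot,\cdot)$ for the inner product of $\ell^2(\Gamma)$. For $d\ge3$, every non-zero measure $\beta$ on $F$ satisfies
\begin{equation}\label{energy}
\capa(F)\ge\beta(F)^2/(\beta,g\beta).
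\end{equation}

\textbf{Definition of FRI:} A path $w=(w(0),\dots,w(k))$ is often identified with its set of vertices. We put $n(w)=k+1$, $\rad(w)=\max_i\dist(w(0),w(i))$ and $\ell_w(x)=|\{i:w(i)=x\}|$. The \emph{shape} of $w$ is the path $w(0)^{-1}w$.

Let $q=T/(T+1)$, and let $P^{(T)}_x$ be the law of the walk from $x$ which survives each step with probability $q$. Then $\FI^{u,T}$ is the Poisson process on finite paths with intensity $u\nu$, where
\[
\nu(w)=\frac D{T+1}P^{(T)}_{w(0)}[w]=D(1-q)^2(q/D)^{n(w)-1}.
\]
It \emph{percolates} if the edges of its paths form an infinite cluster with positive probability, hence almost surely by ergodicity. Each vertex lies in finitely many paths, so this amounts to an infinite chain of distinct paths, each meeting the next. Let
\[
u_*(T)=\inf\{u:\FI^{u,T}\text{ percolates}\}.
\]

\textbf{Path decompositions:} The following facts come from cutting a path at one or two times and using the product form of $\nu$.
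\begin{enumerate}
\item[(P1)] The measure $\ell_w(x)\nu(w)/D$ is the law of the path made of two independent $P_x^{(T)}$-walks, one of them reversed. Its shape has density $n/(T+1)$ with respect to $P_e^{(T)}$.
\item[(P2)] $\sum_w\nu(w)\ell_w(x)\ell_w(y)\le2Dg_T(x,y)$, where $g_T=\sum_nq^np_n$.
\item[(P3)] The paths meeting a finite set $F$ have $\nu$-mass at least $D\capa(F)$. Given its first point $x$ in $F$, the remainder of such a path has law $P_x^{(T)}$.
\end{enumerate}

\section{Statements of Results}

The first theorem is the answer to Bowen's question.

\begin{theorem}\label{main}
If $\Gamma$ is transient, then for every $u>0$, $\FI^{u,T}$ percolates for all large $T$. If $\Gamma$ is recurrent, there is $u>0$ such that $\FI^{u,T}$ percolates for no $T$.
\end{theorem}

It follows from estimates on the critical intensity. Capacity is subadditive, so we may define
\[
\kappa=\lim_{n\to\infty}\frac1nE\big[\capa\{X_0,\dots,X_{n-1}\}\big].
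\]

\begin{theorem}\label{asym}
If $5\le d\le\infty$, then $\kappa>0$ and
\[
\lim_{T\to\infty}Tu_*(T)=\frac1{2D\kappa}.
\]
In the remaining cases, for all large $T$,
\[
\frac cT\le u_*(T)\le\frac{C\log T}T\ \ (d=4),\qquad
\frac c{\sqrt T}\le u_*(T)\le\frac C{\sqrt T}\ \ (d=3),\qquad u_*(T)\ge c\ \ (d\le2).
\]
Moreover, $u_*(T)\ge1/(D(2T+1))$ for every group and every $T>0$.
\end{theorem}

In spite of the lack of monotonicity, the transition in $T$ is therefore asymptotically sharp at low intensity. Let $T_*^-(u)$ be the infimum of the $T$ for which $\FI^{u,T}$ percolates, and $T_*^+(u)$ the supremum of those for which it does not.

\begin{corollary}\label{fiber}
If $5\le d\le\infty$, then $uT_*^-(u)$ and $uT_*^+(u)$ both tend to $1/(2D\kappa)$ as $u\to0$.
\end{corollary}

The criterion that handles $d=\infty$, Proposition \ref{MF}, also applies to Bernoulli percolation.

\begin{theorem}\label{site}
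Every finitely generated group of superpolynomial growth has a Cayley graph on which Bernoulli site percolation satisfies the triangle condition
\[
\sum_{x,y}P_{p_c}[e\leftrightarrow x]\,P_{p_c}[x\leftrightarrow y]\,P_{p_c}[y\leftrightarrow e]<\infty,
\]
and has mean cluster size of order $(p_c-p)^{-1}$ as $p\uparrow p_c$.
\end{theorem}

For non-amenable groups, results of this kind follow from \cite{PSN,Schonmann}. Theorem \ref{site} also covers all amenable groups of exponential or intermediate growth.

\begin{remark}
For $d=4$ our bounds differ by a logarithm. On $\mathbb Z^4$ the upper bound is the right one \cite{CZ}. We do not prove that $T_*^-(u)=T_*^+(u)$.
\end{remark}

\section{Proof of Theorem \ref{main}}

Assume Theorem \ref{asym}. If $\Gamma$ is transient, then $d\ge3$ and $u_*(T)\to0$. So any given $u>0$ exceeds $u_*(T)$ for all large $T$. If $\Gamma$ is recurrent, then $d\le2$, and the last two bounds of Theorem \ref{asym} give $\inf_{T>0}u_*(T)>0$. \qed

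\section{Proof outline of Theorem \ref{asym}}

We split the theorem into four sub-questions:
\begin{enumerate}
\item[\textbf{SQ1}:] $\kappa>0$ for $d\ge5$, and all the lower bounds;
\item[\textbf{SQ2}:] the upper bounds for $d=3,4$;
\item[\textbf{SQ3}:] the upper bound for $5\le d<\infty$;
\item[\textbf{SQ4}:] the upper bound for $d=\infty$.
\end{enumerate}
\textbf{SQ1} is a first moment computation. \textbf{SQ2} and \textbf{SQ3} are proved in Section \ref{poly} by block constructions at scale $\sqrt T$, in the spirit of \cite{PYZ,CZ} and of \cite{Penrose,BCLRZ} respectively. The main work is \textbf{SQ4}, in Section \ref{super}. The rest of this section proves \textbf{SQ1} and defines the restricted model used for \textbf{SQ3} and \textbf{SQ4}.

\subsection{Proof of SQ1}

Let $\sigma,\sigma'$ be independent with law $P_e^{(T)}$, and put $n=n(\sigma)$, $n'=n(\sigma')$. The number of left translates of $\sigma'$ that meet $\sigma$ is
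\[
K(\sigma,\sigma')=|\{xy^{-1}:x\in\sigma,\ y\in\sigma'\}|\le nn'.
\]

\begin{lemma}\label{LLN}
$E[(K-\kappa nn')^2]=o(T^4)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $K_{a,b}$ be the value of $K$ for two independent walks with $n=a$ and $n'=b$. For finite $F$, a first entrance decomposition and time reversal give
\[
\sum_zP_z[X_j\in F\text{ for some }j<b]=\sum_{j<b}\sum_{x\in F}P_x[X_1,\dots,X_j\notin F].
\]
Divided by $b$, this decreases to $\capa(F)$. Taking for $F$ the range of the first walk and using subadditivity, we get $\kappa=\inf_{a,b}E[K_{a,b}]/(ab)$.

Fix $\epsilon>0$ and $a_0,b_0$ with $EK_{a_0,b_0}\le(\kappa+\epsilon)a_0b_0$. Cut the two walks into pieces of $a_0$ and $b_0$ time units. Then $K_{a,b}\le\sum_{i,j}K^{i,j}$, where $i\le\lceil a/a_0\rceil$, $j\le\lceil b/b_0\rceil$, and each $K^{i,j}$ is a copy of $K_{a_0,b_0}$. Two of these variables are independent unless they share an index. By Chebyshev's inequality, $P[K_{a,b}>(\kappa+2\epsilon)ab]\to0$ as $a,b\to\infty$. Since $K_{a,b}/(ab)$ lies in $[0,1]$ and has mean at least $\kappa$, it tends to $\kappa$ in $L^2$. The lemma follows by averaging over $n,n'$.
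\end{proof}

Since $E_e\,g(e,X_j)=\sum_{i\ge j}p_i(e,e)$, the bound \eqref{heat} gives, for finite $d'$ with $3\le d'\le d$,
\begin{equation}\label{selfenergy}
E\sum_{i,j<a}g(X_i,X_j)\le Ca\sum_{j<a}(j+1)^{1-d'/2}.
\end{equation}
For $d'=5$ this is at most $Ca$. So $\kappa>0$ when $d\ge5$, by \eqref{energy} and Jensen's inequality.

By the Mecke formula, the expected number of chains of $k$ distinct paths of $\FI^{u,T}$ whose first path contains $e$ is at most
\[
\Big(\frac{uD}{T+1}\Big)^kE\big[n(\sigma_1)K(\sigma_1,\sigma_2)\cdots K(\sigma_{k-1},\sigma_k)\big]
\le\Big(\frac{uD}{T+1}\Big)^kE[n^2]^{\frac12}E[K^2]^{\frac{k-1}2}.
\]
Here the $\sigma_i$ are i.i.d., and we bounded the operator norm of $K$ by its Hilbert--Schmidt norm. Hence
\[
u_*(T)\ge\frac{T+1}{D\,E[K^2]^{1/2}}.
\]
We always have $E[K^2]^{1/2}\le E[n^2]=(T+1)(2T+1)$. Lemma \ref{LLN} gives $E[K^2]^{1/2}=(2\kappa+o(1))T^2$. If $d<\infty$, then $K\le|B_e(\rad\sigma+\rad\sigma')|$, so \eqref{max} gives $E[K^2]^{1/2}\le CT^{d/2}$ for $T\ge1$. These three estimates yield all the lower bounds. \qed

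\subsection{The restricted model}\label{restricted}

Let $d\ge5$ and fix a large $L$. Put $\xi_T=(T^{-2}E|K-\kappa nn'|)^{1/2}$, which tends to $0$ by Lemma \ref{LLN}. Let $\Sh$ be the finite set of shapes $\sigma$ such that
\[
\frac TL\le n(\sigma)\le LT,\qquad(\ell_\sigma,g\ell_\sigma)\le LT,\qquad E\big[|K-\kappa nn'|\ \big|\ \sigma\big]\le\xi_TT^2,
\]
and also $\rad\sigma\le L\sqrt T$ if $d<\infty$. Let $\X$ be the set of paths whose shape is in $\Sh$. On $\X$ we define
\[
m=\nu/T,\qquad h=n/T,\qquad A(w,w')=\mathbf 1\{w\cap w'\ne\emptyset\}.
\]
The paths of $\FI^{t/T,T}$ that belong to $\X$ form a Poisson process of intensity $tm$. Kernels on $\X$ act and are multiplied with respect to $m$:
\[
Af(w)=\sum_vA(w,v)f(v)m(v),\qquad A^2(w,w')=\sum_vA(w,v)A(v,w')m(v).
\]
Finally, set $\lambda=qD\kappa\,E[h(\sigma)^2;\sigma\in\Sh]$.

\begin{lemma}\label{good}
As $T\to\infty$ and then $L\to\infty$, we have $P[\sigma\notin\Sh]\to0$ and $\lambda\to2D\kappa$. For each fixed large $L$:
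\begin{enumerate}
\item there is a probability measure $\varpi$ on $\Sh$ such that, for every function $\phi$ of the shape, $|A(\phi h)/h-\lambda\varpi(\phi)|\le DL^2\xi_T\sup|\phi|$;
\item $\sup A^3\to0$ as $T\to\infty$;
\item if $d'\le d$ is finite and $k>d'/2$ is an integer, then $\sup A^{k+1}\le CT^{2-d'/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first limit follows from Markov's inequality, \eqref{selfenergy} and \eqref{max}. The second then follows because $E[h^2]\to2$ and $E[h^4]$ stays bounded.

If $w$ has shape $\sigma$, then
\[
A(\phi h)(w)=\frac D{T(T+1)}E\big[K(\sigma,\sigma')\phi(\sigma')h(\sigma');\,\sigma'\in\Sh\ \big|\ \sigma\big].
\]
Replacing $K$ by $\kappa T^2h(\sigma)h(\sigma')$ changes this by at most $DL\xi_T\sup|\phi|$. This proves (1), with $\varpi$ proportional to $h^2P_e^{(T)}$ on $\Sh$.

Since $A(w,w')\le(\mathbf 1_w,\mathbf 1_{w'})$, property (P2) gives
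\[
A^{k+1}(w,w')\le(2D/T)^k(\mathbf 1_w,g_T^k\mathbf 1_{w'}),\qquad g_T^k\le\sum_i(i+1)^{k-1}q^ip_i.
\]
Now $(\mathbf 1_w,p_i\mathbf 1_{w'})\le\min\{LT,(LT)^2\sup p_i\}$. Together with \eqref{heat} this gives (3). For $k=2$ it gives $\sup A^3\le C\sum_i(i+1)\min\{T^{-1},(i+1)^{-5/2}\}$, which tends to $0$.
\end{proof}

\section{Proof of SQ2 and SQ3}\label{poly}

In this section $3\le d<\infty$, $T$ is large and $R=\sqrt T$.

\subsection{A planar grid}

\begin{lemma}\label{grid}
There are points $x_z\in\Gamma$, $z\in\mathbb Z^2$, such that $\dist(x_z,x_{z'})\le R$ when $z,z'$ are neighbors, and $\dist(x_z,x_{z'})\ge cR$ when $z\ne z'$. Consequently, a ball of radius $rR$ contains at most $C(r)$ of them.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a torsion-free nilpotent subgroup of finite index. There are a homomorphism $\phi:\Gamma_0\to\mathbb Z$, an element $a$ with $\phi(a)=1$, and a central element $b\ne e$ of $\Gamma_0$ with $\phi(b)=0$. Indeed, if $\Gamma_0$ is abelian it is $\mathbb Z^d$. Otherwise we take $b$ in the last non-trivial term of the lower central series, and use that the abelianization is infinite.

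Let $i_0=\lfloor R/|a|\rfloor$, and let $j_0$ be the largest integer with $|b^{j_0}|\le R$. Put $x_{(i,j)}=a^{ii_0}b^{jj_0}$. Neighbors are within distance $R$. Points with different $i$ are at distance at least $cR$, because $\phi$ is Lipschitz. Distinct points with the same $i$ are at distance at least $R-|b|$, by the maximality of $j_0$. The last claim follows by comparing volumes.
\end{proof}

We use the following standard fact \cite[Lemma 1]{GM}. Declare $0\in\mathbb Z^2$ occupied. Repeatedly pick, by a fixed rule, an untested neighbor $z'$ of an occupied site $z$, and test whether $z'$ is occupied. If every test succeeds with conditional probability at least $0.99$ given the past, then infinitely many sites are occupied with positive probability.

\subsection{Proving SQ2}

Let $\varphi_T=\sqrt T$ if $d=3$ and $\varphi_T=T/\log T$ if $d=4$.

\begin{lemma}\label{capstep}
There are $c_0,L,C_0>0$ with $\capa(B_e(R))\ge c_0R^{d-2}$ and the following property. Let $u\ge C_0/\varphi_T$ and $\dist(x,y)\le R$, and let $F\subset B_x(R)$ satisfy $\capa(F)\ge c_0R^{d-2}$. With probability at least $0.99$, the paths of $\FI^{u,T}$ that meet $F$ and have radius at most $LR$ cover a subset of $B_y(R)$ of capacity at least $c_0R^{d-2}$.
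\end{lemma}

\begin{proof}
By (P3), the expected number $N$ of paths meeting $F$ is at least $uDc_0R^{d-2}$. For such a path $w$, let $\beta_w$ be the measure that counts its visits to $B_y(R)$ between $T/2$ and $T$ steps after its first visit to $F$. By (P3) and \eqref{ball}, the expected number of paths with $\beta_w(\Gamma)\ge c_1T$ is at least $c_1N$, for some $c_1>0$.

Let $\beta=\sum_w\beta_w$. By \eqref{heat}, $E\beta(v)\le CNTR^{-d}$ for every $v$. We use \eqref{greenball} for pairs of distinct paths and \eqref{selfenergy} for a single path, and obtain
\[
E(\beta,g\beta)\le C_1T^2\big(N^2R^{2-d}+N/\varphi_T\big).
\]
The constants $c_1,C_1$ do not depend on $c_0,L,C_0$. Fix $c_0\le c_1^4/(6400C_1)$, small enough that also $\capa(B_e(R))\ge c_0R^{d-2}$. This is possible by \eqref{greenball} and \eqref{energy}.

The expected number of paths that meet $B_x(R)$ and have radius more than $LR$ is at most $CuT^{-1}E[(R+\rad\sigma)^d;\rad\sigma>LR]$. By \eqref{max} we can fix $L$ so that this is at most $c_1N/2$.

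Finally take $C_0$ large. Then $N$ is large and $N\varphi_T\ge R^{d-2}$. With probability at least $0.995$, the paths of radius at most $LR$ contribute mass at least $c_1^2NT/4$ to $\beta$. With probability at least $0.995$, $(\beta,g\beta)\le400C_1T^2N^2R^{2-d}$. Now apply \eqref{energy} to the contribution of these paths.
\end{proof}

By Lemma \ref{grid} we can color $\mathbb Z^2$ with a bounded number $Q$ of colors so that the balls $B_{x_z}((2L+2)R)$ of each color are disjoint. For $u=QC_0/\varphi_T$, split $\FI^{u,T}$ into $Q$ independent copies of $\FI^{u/Q,T}$, one for each color.

An occupied site $z$ carries a set $F_z\subset B_{x_z}(R)$ of capacity at least $c_0R^{d-2}$, starting from $F_0=B_{x_0}(R)$. To test $z'$, we apply Lemma \ref{capstep} to $F_z$ and $y=x_{z'}$, using the copy of the color of $z'$. If it succeeds, $F_{z'}$ is the covered set. Different tests use disjoint parts of the Poisson process. So infinitely many sites are occupied with positive probability. Every $F_z$ is connected to the finite set $F_0$, so $\FI^{u,T}$ percolates. \qed

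\subsection{Proving SQ3}

Let $5\le d<\infty$ and $t>1/(2D\kappa)$. We use the restricted model, with $L$ so large that $\liminf_{T\to\infty}t\lambda>1$. Consider the branching process on $\X$ in which the children of $w$ form a Poisson process of intensity $tA(w,\cdot)m$. By Lemma \ref{good}(1), the mean number of children is bounded uniformly in $w$ and $T$.

\begin{lemma}\label{steer}
If $L$ is large, there is an integer $k_0$ such that the following holds for large $T$. If $w\in\X$ and $\dist(w(0),y)\le2R$, then the expected number of descendants of $w$ in generation $k_0$ that start in $B_y(R)$ is at least $5$.
\end{lemma}

\begin{proof}
\emph{Steering.} Say that $w$ is \emph{anchored} at $x$ if it spends at least $c_1T$ time units in $B_x(R)$. A ball of radius $LR$ is covered by boundedly many balls of radius $R$. So if $c_1=c_1(L)$ is small, every $w\in\X$ is anchored at some point of $B_{w(0)}(LR)$.

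Let $w\in\X$ be anchored at $x$, and let $\dist(x,x')\le R$. Let $\mathcal Y$ be the set of paths in $\X$ that start in $B_{x'}(R)$ and are anchored at $x'$. We claim that
\begin{equation}\label{onestep}
A\mathbf 1_{\mathcal Y}(w)\ge c_2(L)>0.
\end{equation}
Consider the two-sided walk of (P1) through a point of $B_x(R)$. By \eqref{ball}, with probability at least some $c_3>0$ independent of $L$, it has $T\le n\le3T+1$, starts in $B_{x'}(R)$, and is anchored at $x'$. The probability that $n\le3T+1$ and its shape is not in $\Sh$ is at most $3P[\sigma\notin\Sh]$, which is at most $c_3/2$ for large $L$ and $T$. Therefore, using (P2) for the second bound,
\[
\sum_{v\in\mathcal Y}(\ell_w,\ell_v)m(v)\ge\frac{Dc_1c_3}2,\qquad
\sum_v(\ell_w,\ell_v)^2m(v)\le\frac{2D}T(\ell_w,g\ell_w)\le2DL.
\]
The Cauchy--Schwarz inequality gives \eqref{onestep}.

\emph{Growth.} Fix an integer $j>d$ and let $f=A^j(w,\cdot)$. By Lemma \ref{good}(3), $\|f\|^2_{L^2(m)}=A^{2j}(w,w)\le CT^{2-d/2}$. By Lemma \ref{good}(1), $Ah=(\lambda+o(1))h$ as $T\to\infty$. So the norm of $A$ on $L^2(m)$ is at most $\lambda+o(1)$, by Schur's test, and $A^{j+k}h(w)\ge(\lambda-o(1))^{j+k}/L$ for every fixed $k$.

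Let $f'$ be the restriction of $h$ to the paths whose distance from $w$ in the graph $(\X,A)$ lies in $(j+k^{2/3},j+k]$. These paths start within distance $CkR$ of $w(0)$, so $\|f'\|^2_{L^2(m)}\le Ck^dT^{d/2-2}$. Carne's inequality \cite{Carne} says that if the supports of $f$ and $f'$ are at graph distance at least $r$, then $\langle f,A^kf'\rangle\le2\|A\|_{2\to2}^k\,e^{-r^2/(2k)}\|f\|_{L^2(m)}\|f'\|_{L^2(m)}$. Hence
\[
A^{j+k}f'(w)\le C(\lambda+o(1))^kk^{d/2}e^{-k^{1/3}/2}.
\]
So for $k$ large and then $T$ large, generation $j+k$ contains on average at least $c(t\lambda)^k$ paths within graph distance $j+k^{2/3}$ of $w$.

Each of these paths is anchored within distance $k'R$ of $y$, where $k'=\lceil Ck^{2/3}\rceil$. Apply \eqref{onestep} $k'$ times along a geodesic ending at $y$. In generation $k_0=j+k+k'$, the expected number of paths starting in $B_y(R)$ is then at least $c(t\lambda)^k(tc_2)^{k'}$. This exceeds $5$ when $k$ is large.
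\end{proof}

By Lemma \ref{steer} and the inequalities of Chebyshev and Markov, there are integers $J,M$, independent of $T$, with the following property. Let $z,z'$ be neighbors, and run the branching process for $k_0$ generations from any $J$ paths that start in $B_{x_z}(R)$. With probability at least $0.995$, the total population is at most $M$, and at least $4J$ paths of the last generation start in $B_{x_{z'}}(R)$.

We now find these branching processes inside the Poisson process. Let $\eta=\sup A^3$, so $\eta\to0$. Call $w,w'$ \emph{separated} if $A^2(w,w')\le\sqrt\eta$. For all $w,w'\in\X$,
\begin{equation}\label{sep}
\sum_vA(w,v)\,\mathbf 1\{v,w'\text{ are not separated}\}\,m(v)\le A^3(w,w')/\sqrt\eta\le\sqrt\eta.
\end{equation}
We keep a list of pairwise separated paths, some of which are marked as \emph{processed}. Initially it consists of $4J$ deterministic paths starting in $B_{x_0}(R)$. For large $T$ these can be chosen one after another, by Lemma \ref{steer} and \eqref{sep}.

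To process a listed path $w$, reveal the Poisson paths in $\X$ that meet $w$ but no previously processed path. Add independent \emph{fictitious} paths, with intensity $tm$, on the remaining neighbors of $w$. Given the past, the result has exactly the offspring law of $w$. A \emph{mishap} occurs if some child is fictitious, or is not separated from a listed path or from another child. If there is no mishap, the children join the list. Otherwise they are discarded.

When a site $z$ becomes occupied, it owns $4J$ unprocessed listed paths starting in $B_{x_z}(R)$, namely $J$ for each neighbor. To test $z'$, we process $k_0$ generations from the corresponding $J$ paths. The test stops and fails if a mishap occurs or the population would exceed $M$. Otherwise it succeeds if the last generation has at least $4J$ paths starting in $B_{x_{z'}}(R)$.

All paths of this test lie within distance $CR$ of $x_z$. By Lemma \ref{grid}, at any time at most $CM$ listed paths are within graph distance $3$ of the path being processed. By separation and \eqref{sep}, processing one path causes a mishap with conditional probability at most $CM\sqrt\eta$. So each test succeeds with conditional probability at least $0.995-CM^2\sqrt\eta$, which exceeds $0.99$ for large $T$. Every listed path is connected to one of the finitely many initial ones. Hence $\FI^{t/T,T}$ percolates. \qed

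\section{Proof of SQ4}\label{super}

We state and prove a general criterion, and then check it for the restricted model.

\subsection{A mean-field criterion}

Let $\X$ be a countable set with positive weights $m$. Let $A$ be the adjacency kernel of an infinite, connected, locally finite graph on $\X$, with $A(w,w)=1$. Let $h$ be a positive function. We assume that some group acts on $\X$ with finitely many orbits and preserves $m$, $A$ and $h$. Products of kernels, the inner product $\langle\cdot,\cdot\rangle$ and the norms $\|f\|_1,\|f\|_2$ refer to $m$. The identity operator is $I$, and $k\circ k'$ is the pointwise product. Inequalities between kernels are pointwise.

For a symmetric kernel $k\ge0$, put $\|k\|=\sup(kh/h)$. When this is finite, define the Dirichlet form
\begin{align*}
\En_k(f)&=\frac12\sum_{w,v}k(w,v)h(w)h(v)\Big(\frac{f(w)}{h(w)}-\frac{f(v)}{h(v)}\Big)^2m(w)m(v)\\
&=\Big\langle f,\frac{kh}hf\Big\rangle-\langle f,kf\rangle.
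\end{align*}

Let $\omega_t$ be the Poisson process of intensity $tm$, coupled increasingly in $t$. For $w,v\in\X$, write $w\leftrightarrow v$ if some chain of adjacent elements goes from $w$ to $v$ and has all its \emph{intermediate} elements in $\omega_t$. Let $\tau_t(w,v)$ be the probability of this event, so that $\tau_0=A$. Put
\[
\chi(t)=\|\tau_t\|,\qquad t_c=\sup\{t:\chi(t)<\infty\}.
\]

\begin{lemma}\label{sharp}
The process $\omega_t$ has an infinite cluster if $t>t_c$, and none if $t<t_c$.
\end{lemma}

\begin{proof}
The mean cluster size is finite exactly when $\chi(t)<\infty$, which gives the second claim. For Bernoulli site percolation on a connected, locally finite, quasi-transitive graph, the mean cluster size is finite for all $p<p_c$ \cite{AV}. Given $t>t_c$, choose invariant positive integers $N_w$ and $0<s<s'$ with $t_cm(w)<sN_w<s'N_w<tm(w)$. Replace each $w$ by $N_w$ mutually adjacent copies, each open with probability $1-e^{-s}$. The mean cluster size is infinite. So there is percolation at $1-e^{-s'}$, and hence in $\omega_t$.
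\end{proof}

\begin{proposition}\label{MF}
For every $L\ge1$ and $\epsilon>0$ there is $\eta>0$ with the following property. Suppose that $1/L\le h\le L$, and that for some $\lambda\in[1/L,L]$ and some probability measure $\varpi$ on the orbits:
\begin{enumerate}
\item[(H1)] $|A(\phi h)/h-\lambda\varpi(\phi)|\le\eta\sup|\phi|$ for every invariant function $\phi$;
\item[(H2)] $\sup A^3\le\eta$;
\item[(H3)] $\|f\|_2^2\le r\En_A(f)+\eta r^{-5}\|f\|_1^2$ for every $r\ge4L$ and $f\in L^1(m)$.
\end{enumerate}
Then $|\lambda t_c-1|\le\epsilon$, and for all $t<t_c$,
\[
|(t_c-t)\chi(t)-1|\le\epsilon,\qquad\sup\tau_t^3\le\epsilon.
\]
\end{proposition}

Here is the idea. While the triangle $\tau^3$ is small, raising $t$ by $\delta$ turns $\tau$ into roughly $\tau+\delta\tau^2$. On slowly varying functions, the Dirichlet form then grows twice as fast as $\chi$, in relative terms. So $\tau/\chi$ smooths like a walk with almost $\chi$ steps. By (H3) this keeps the square $\tau^4$ below a small power of $\chi$. The square controls the growth of the triangle, which therefore stays small.

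\subsection{Two inequalities for the two-point function}

Put $\Psi_t=I+t\tau_t$.

\begin{lemma}\label{two}
Let $\chi(t)<\infty$, $t'=t+\delta>t$, $\tau=\tau_t$ and $\tau'=\tau_{t'}$. Then $\tau'\le\sum_{i\ge0}\delta^i\tau^{i+1}$. If also $\chi(t')<\infty$, then
\begin{equation}\label{both}
0\le\tau+\delta\tau\tau'-\tau'\le\delta\,\Psi_tH\Psi_{t'},\qquad
H=\tau\circ(\tau\tau')+\delta\,(\tau\tau')\circ(\tau\tau').
\end{equation}
\end{lemma}

\begin{proof}
Call the points of $\omega_{t'}-\omega_t$ \emph{new}. Cut a shortest chain in $\omega_{t'}$ at all its new points, or only at the first one. The Mecke formula and the BK inequality for Poisson processes \cite{vdB} give the series bound and the left inequality of \eqref{both}. The same tools, applied at the branch point of two chains, give
\begin{equation}\label{tree}
P[w\leftrightarrow v_1,\ w\leftrightarrow v_2\text{ in }\omega_t]\le\sum_a\Psi_t(w,a)\tau_t(a,v_1)\tau_t(a,v_2)m(a).
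\end{equation}

Fix $w,w'$ and let $\mathcal N=\{v:w\leftrightarrow v\text{ in }\omega_t\}$. Exploring from $w$ reveals $\omega_t$ only on $\mathcal N$. So, given $\mathcal N$, the restriction $\widetilde\omega$ of $\omega_{t'}$ to $\X\setminus\mathcal N$ and the new points in $\mathcal N$ are independent Poisson processes, of intensities $t'm$ and $\delta m$. Let $Z$ be the number of new points $v\in\mathcal N$ with $v\leftrightarrow w'$ in $\widetilde\omega$. Then
\[
\tau'(w,w')-\tau(w,w')\ge P[w'\notin\mathcal N,\ Z\ge1]\ge E[Z]-E[Z;\,w'\in\mathcal N]-E[Z(Z-1)].
\]
We bound the three terms in turn.

Deleting the points in a fixed set $\mathcal N$ lowers $\tau'(v,w')$ by at most $t'\sum_{b\in\mathcal N}\tau'(v,b)\tau'(b,w')m(b)$. With \eqref{tree} for the pair $v,b$, this gives
\[
E[Z]\ge\big(\delta\tau\tau'-\delta\,\Psi_t[\tau\circ(\tau\tau')]\,t'\tau'\big)(w,w').
\]
With \eqref{tree} for the pair $v,w'$,
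\[
E[Z;\,w'\in\mathcal N]\le\delta\sum_vP[v,w'\in\mathcal N]\,\tau'(v,w')m(v)\le\delta\big(\Psi_t[\tau\circ(\tau\tau')]\big)(w,w').
\]
With \eqref{tree} from $w$ at level $t$, and from $w'$ at level $t'$,
\[
E[Z(Z-1)]\le\delta^2\big(\Psi_t[(\tau\tau')\circ(\tau\tau')]\Psi_{t'}\big)(w,w').
\]
Adding these bounds proves the right inequality of \eqref{both}.
\end{proof}

We also need three facts about Dirichlet forms. Let $k,k'\ge0$ be symmetric kernels.
\begin{enumerate}
\item[(E1)] $\En_k$ is linear and increasing in $k$, and ignores the diagonal of $k$. By Schur's test, the operator norm of $k$ is at most $\|k\|$, so $\En_k(f)\le2\|k\|\|f\|_2^2$.
\item[(E2)] $\En_{kk'k}\le6\|k\|\|k'\|\En_k+3\|k\|^2\En_{k'}$. To see this, split the increment of $f/h$ into three steps and use $(x+y+z)^2\le3(x^2+y^2+z^2)$.
\item[(E3)] Let $\Pi$ be obtained from $k/\|k\|$ by adding the non-negative diagonal term that makes $\Pi h=h$. Then $\Pi$ is self-adjoint with spectrum in $[-1,1]$, $\En_\Pi=\En_k/\|k\|$, and $\En_{\Pi^i}(f)=\langle f,(I-\Pi^i)f\rangle$. Since $1-x^i\le i(1-x)$ on $[-1,1]$, we get $\En_{k^i}\le i\|k\|^{i-1}\En_k$.
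\end{enumerate}

\subsection{Proof of Proposition \ref{MF}}

Fix $a\in(0,10^{-4}]$, small in terms of $\epsilon$. Constants now depend only on $L$ and $a$, and $\eta$ is small in terms of both. Define
\[
t_0=0,\qquad\chi_j=\chi(t_j),\qquad\delta_j=a/\chi_j,\qquad t_{j+1}=t_j+\delta_j,\qquad z_j=e^{aj}.
\]
Write $\tau_j$ for $\tau_{t_j}$, and let $\Pi_j$ be the kernel associated with $\tau_j$ in (E3). By (H1), $|\chi_0-\lambda|\le\eta$. The series bound of Lemma \ref{two} and (E3) give
\begin{equation}\label{apriori}
\chi_{j+1}\le\frac{\chi_j}{1-a},\qquad\En_{\tau_{j+1}}\le\frac{\En_{\tau_j}}{(1-a)^2}.
\end{equation}
In particular $c\le\chi_j\le Cz_j^{1.01}$ and $\En_{\tau_j}\le z_j^{2.02}\En_A$. Define
\[
\J_j(f)=\inf_{f'\in L^2(m)}\Big\{0.99\,\|f-f'\|_2^2+z_j^{0.9}\,\En_{\Pi_0}(f')\Big\}.
\]
We prove by induction that, for a suitable constant $C_*$ and all $i\ge0$,
\begin{enumerate}
\item[(a$_i$)] $\chi_i\ge(1+a-a^2)\chi_{i-1}$, if $i\ge1$;
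\item[(b$_i$)] $\sup\tau_i^4\le C_*\eta\,z_i^{0.1}$;
\item[(c$_i$)] $\En_{\Pi_i}(f)\ge\J_i(f)$ for all $f\in L^2(m)$.
\end{enumerate}
For $i=0$, (b$_0$) follows from (H2) and $A\mathbf 1\le C$, and (c$_0$) follows by taking $f'=f$. Assume the three statements for all $i\le j$. By (a),
\begin{equation}\label{steps}
\delta_i\le Cz_i^{-0.99}\quad(i\le j),\qquad t_{j+1}\le C.
\end{equation}
Below we write $\tau=\tau_j$, $\tau'=\tau_{j+1}$, $\chi=\chi_j$, $\delta=\delta_j$, $\Pi=\Pi_j$ and $z=z_j$.

\medskip\textbf{Step 1: the square.}
We first show that there is $j_0=j_0(L,a)$ such that, if $j\ge j_0$, every $f\ge0$ in $L^1(m)$ satisfies
\begin{equation}\label{contract}
\langle f,\Pi f\rangle\le0.02\,\|f\|_2^2+C\eta z^{-4.5}\|f\|_1^2.
\end{equation}
The minimizer in $\J_j(f)$ is $f'=(I+\alpha(I-\Pi_0))^{-1}f$, with $\alpha=z^{0.9}/0.99$. It is a convex combination of the functions $\Pi_0^if$. So $f'\ge0$ and $\langle h,f'\rangle=\langle h,f\rangle$, whence $\|f'\|_1\le L^2\|f\|_1$. Moreover $z^{0.9}\En_A(f')/\chi_0\le\J_j(f)\le\|f\|_2^2$.

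For $j\ge j_0$ we may apply (H3) with $r=10^{-6}z^{0.9}/\chi_0$. This gives
\[
\|f'\|_2^2\le10^{-6}\|f\|_2^2+C\eta z^{-4.5}\|f\|_1^2.
\]
Since $\|f-f'\|_2^2\ge0.999\|f\|_2^2-10^3\|f'\|_2^2$, we get $\J_j(f)\ge0.98\|f\|_2^2-C\eta z^{-4.5}\|f\|_1^2$. Now \eqref{contract} follows from (c$_j$).

Let $f_w=\tau^2(w,\cdot)$. By Cauchy--Schwarz, $\sup\tau^4=\sup_w\|f_w\|_2^2$. Also $\|f_w\|_1^2\le C\chi^4\le Cz^{4.04}$. The series bound and $\delta\tau\le a\Pi$ give $\tau'^2(w,\cdot)\le(I-a\Pi)^{-2}f_w$. Hence
\[
\|\tau'^2(w,\cdot)\|_2^2\le\langle f_w,(I-a\Pi)^{-4}f_w\rangle\le(1+11a^2)\|f_w\|_2^2+4a\langle f_w,\Pi f_w\rangle.
\]
If $j<j_0$, iterating the first inequality gives $\sup\tau'^4\le(1-a)^{-4j_0}\sup A^4\le C\eta$. If $j\ge j_0$, then \eqref{contract} gives
\[
\sup\tau'^4\le(1+0.09a)\sup\tau^4+C\eta.
\]
The constants of this step do not depend on $C_*$. So we can fix $C_*$ large enough that (b$_{j+1}$) follows in both cases.

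\medskip\textbf{Step 2: the triangle and the weighted triangle.}
By \eqref{both}, $\tau_{i+1}-\tau_i\le\delta_i\tau_{i+1}^2$. Telescoping gives
\begin{equation}\label{telescope}
\tau_{i+1}^k-\tau_i^k\le k\delta_i\,\tau_{i+1}^{k+1}.
\end{equation}
Take $k=3$ and sum over $i$, using (H2), (b) and \eqref{steps}. This yields
\begin{equation}\label{triangle}
\sup\tau'^3\le C\eta.
\end{equation}

Fix $f\in L^2(m)$ and put $\theta(w,v)=\big(f(w)/h(w)-f(v)/h(v)\big)^2$. Consider the $k$-gon with one weighted side,
\[
W_k(i)=\sum_{w,v}\tau_i(w,v)\,\tau_i^{k-1}(w,v)\,\theta(w,v)\,m(w)m(v).
\]
Since $\theta(w,v)\le2\theta(w,b)+2\theta(b,v)$ and the polygon is cyclically symmetric,
\begin{equation}\label{diag}
\sum_{w,v}\tau_i^2(w,v)\,\tau_i^{k-2}(w,v)\,\theta(w,v)\,m(w)m(v)\le4W_k(i).
\end{equation}
From \eqref{telescope} and \eqref{diag} we get
\begin{equation}\label{Wrec}
W_k(i+1)\le W_k(i)+(k+3)\,\delta_iW_{k+1}(i+1).
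\end{equation}

For $i\le j+1$ we have $W_5(i)\le C\sup\tau_i^4\cdot\En_{\tau_i}(f)\le C\eta z_i^{2.12}\En_A(f)$. Similarly $W_4(0)\le C\eta\En_A(f)$.

We also claim that $W_3(0)\le C\sqrt\eta\,\En_A(f)$. The adjacent pairs with $A^2(w,v)\le\sqrt\eta$ contribute at most this much. Let $B$ be the indicator of the remaining adjacent pairs, so that $B\mathbf 1(w)\le A^3(w,w)/\sqrt\eta\le\sqrt\eta$. Their contribution is
\[
\sum_{w,v,b}B(w,v)A(w,b)A(b,v)\,\theta(w,v)\,m(w)m(v)m(b).
\]
By $\theta(w,v)\le2\theta(w,b)+2\theta(b,v)$ and $A\le1$, this is at most $C\sup(B\mathbf 1)\,\En_A(f)$. The claim follows.

Summing \eqref{Wrec} twice, with \eqref{steps}, we obtain
\begin{equation}\label{W}
W_4(j+1)\le C\eta\,z^{1.13}\En_A(f),\qquad W_3(j+1)\le C\sqrt\eta\,z^{0.14}\En_A(f).
\end{equation}

Now define the symmetric kernel $G=\tau'\circ\tau'^2+\delta\,\tau'^2\circ\tau'^2$. By \eqref{triangle}, (b$_{j+1}$) and \eqref{steps}, $\|G\|\le C\eta$. By \eqref{diag} and \eqref{W}, $\En_G\le C\sqrt\eta\,z^{0.14}\En_A$. So for all $f,f'$,
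\[
\En_G(f)\le2\En_G(f-f')+2\En_G(f')\le C\sqrt\eta\,\big(\|f-f'\|_2^2+z^{0.14}\En_{\Pi_0}(f')\big).
\]
Taking the infimum over $f'$ and using (c$_j$), we conclude that
\begin{equation}\label{G}
\|G\|\le C\eta,\qquad\En_G\le C\sqrt\eta\,\J_j\le C\sqrt\eta\,\En_\Pi.
\end{equation}

\medskip\textbf{Step 3: the row sums are almost constant.}
Let $\rho=\tau h/h$, an invariant function with maximum $\chi$. Apply \eqref{both} between the levels $0$ and $t_j$. The corresponding kernel $H$ satisfies
\[
H\mathbf 1(w)=(A\tau A)(w,w)+t_j(A\tau^2A)(w,w)\le C\eta,
\]
by $A\le\tau$, $A\mathbf 1\le C$ and \eqref{triangle}. Since $\Psi_0=I$ and $\|\Psi_{t_j}\|\le C\chi$, it follows that
\[
\big|\rho-A\big((1+t_j\rho)h\big)/h\big|\le C\eta\chi.
\]
By (H1), the second term inside the absolute value is within $C\eta\chi$ of a constant. Hence
\begin{equation}\label{rows}
(1-C\eta)\chi\le\rho\le\chi.
\end{equation}

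\medskip\textbf{Step 4: growth of $\chi$ and of the Dirichlet form.}
Let $\Psi=\Psi_{t_{j+1}}$. Since $\tau\le\tau'$, \eqref{both} gives
\begin{equation}\label{key}
\tau'+\delta\,\Psi G\Psi\ge\tau+\delta\tau^2.
\end{equation}
We have $\|\Psi\|\le C\chi$, so $\delta\|\Psi G\Psi\|\le C\eta\chi$. Apply \eqref{key} to $h$ and use \eqref{rows}. This gives $\chi_{j+1}\ge(1+a-C\eta)\chi$, which proves (a$_{j+1}$).

By \eqref{apriori}, $\En_\Psi\le C\En_\tau$. So (E2) and \eqref{G} give $\delta\En_{\Psi G\Psi}\le C\sqrt\eta\,\En_\tau$. By \eqref{rows}, the diagonal term added in the definition of $\Pi$ is at most $C\eta I$. Thus $\Pi^2\le\tau^2/\chi^2+C\eta\,\tau/\chi$ off the diagonal, and
\[
\En_{\tau^2}/\chi^2\ge\En_{\Pi^2}-C\eta\,\En_\Pi.
\]
Let $\Lambda=I-\Pi$, whose spectrum lies in $[0,2]$, and note that $I-\Pi^2=\Lambda(2-\Lambda)$. Take Dirichlet forms in \eqref{key} and use $\chi_{j+1}\le\chi/(1-a)$. For small $\eta$ we obtain
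\begin{equation}\label{gain}
\begin{split}
\En_{\Pi_{j+1}}(f)&\ge(1-a)\big\langle f,\Lambda\big(1+a(2-\Lambda)-a^2\big)f\big\rangle\\
&\ge\big\langle f,\Lambda\big(1+a-a\Lambda-3a^2\big)f\big\rangle.
\end{split}
\end{equation}

It remains to compare this with $\J_{j+1}(f)$. Put $f_1=f-a\Lambda f$ and $\gamma=1+0.99a$, so that $\gamma\ge e^{0.9a}$. For every $f'$,
\[
\|f-f'\|_2^2\le\gamma\|f_1-f'\|_2^2+\frac\gamma{\gamma-1}\|f-f_1\|_2^2.
\]
Therefore $\J_{j+1}(f)\le\gamma\J_j(f_1)+\gamma a\|\Lambda f\|_2^2$. Apply (c$_j$) to $f_1$:
\begin{align*}
\J_{j+1}(f)&\le\gamma\big\langle f,\Lambda\big((1-a\Lambda)^2+a\Lambda\big)f\big\rangle\\
&\le\big\langle f,\Lambda\big(1+0.99a-a\Lambda+5a^2\big)f\big\rangle.
\end{align*}
Since $8a^2\le0.01a$, this is at most the right side of \eqref{gain}. This proves (c$_{j+1}$) and completes the induction.

\medskip\textbf{Conclusion.}
Every $\chi_j$ is finite and $\chi_j\to\infty$, so $t_j\uparrow t_c$. Summing the $\delta_i$ with the help of (a) and \eqref{apriori} gives
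\[
1\le(t_c-t_j)\chi_j\le1+3a.
\]
By monotonicity in $t$, we get $1-a\le(t_c-t)\chi(t)\le(1+3a)/(1-a)$ for all $t<t_c$. The case $t=0$ gives the estimate of $\lambda t_c$. The bound on $\tau_t^3$ is \eqref{triangle}. \qed

\subsection{Proving SQ4}

The next lemma allows polynomial losses when checking (H3).

\begin{lemma}\label{check}
Suppose that $\lambda\in[1/L,L]$ and $Ah\ge\lambda h/2$. Suppose also that, for an even integer $k$ and some $N\ge b\ge1$,
\[
\sup A^k\le bN^{-11},\qquad
\|f\|_2^2\le bN\big(r\En_A(f)+r^{-12}\|f\|_1^2\big)\quad\text{for all $f$ and all }r\ge1.
\]
Then \textup{(H3)} holds with $\eta=C(L,k,b)/N$.
\end{lemma}

\begin{proof}
For $r\ge N^2$, use the second hypothesis with $r/(bN)$ in place of $r$. The coefficient of $\|f\|_1^2$ becomes $(bN)^{13}r^{-12}\le b^{13}N^{-1}r^{-5}$.

For $4L\le r\le N^2$, use that $x\le\lambda/4+(4/\lambda)^{k-1}x^k$ for all real $x$. By the spectral theorem,
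\[
\En_A(f)\ge\frac\lambda4\|f\|_2^2-(4/\lambda)^{k-1}\sup A^k\,\|f\|_1^2.
\]
This suffices, because $4/\lambda\le r$ and $N^{-11}\le N^{-1}r^{-5}$.
\end{proof}

Let $d=\infty$ and consider the restricted model of Section \ref{restricted}, with $L$ large and fixed. The paths of $\X$ starting at a given vertex have mass $m_0\asymp T^{-2}$. Since $P[\sigma\notin\Sh]$ is small, those with a prescribed first step have mass at least $cm_0$. In particular the graph $(\X,A)$ is connected. By Lemma \ref{good}, (H1) and (H2) hold with $\eta\to0$ as $T\to\infty$.

To check (H3), let $F(x)$ and $V(x)$ be the mean and the variance of $f/h$ over the paths of $\X$ starting at $x$, weighted by $m$. Any two of these paths meet, so $\sum_xV(x)\le Cm_0^{-2}\En_A(f)$.

A path $w$ whose first step is $(x,xs)$ meets every path starting at $x$ or at $xs$. Bound $(F(x)-F(xs))^2$ by
\[
2\big((f/h)(w)-F(x)\big)^2+2\big((f/h)(w)-F(xs)\big)^2,
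\]
apply Jensen's inequality to both terms, and average over such $w$. This gives $\sum_{x,s}(F(xs)-F(x))^2\le Cm_0^{-2}\En_A(f)$.

Finally, $\|f\|_2^2\le Cm_0\sum_x(V(x)+F(x)^2)$ and $\sum_x|F(x)|\le C\|f\|_1/m_0$. So \eqref{nash} with $d'=24$ yields
\[
\|f\|_2^2\le CT^2\big(r\En_A(f)+r^{-12}\|f\|_1^2\big),\qquad r\ge1.
\]
Lemma \ref{good}(3) with $d'=48$ gives $\sup A^{26}\le CT^{-22}$. By Lemma \ref{check} with $N=T^2$, (H3) holds with $\eta\to0$.

Proposition \ref{MF} now gives $\lambda t_c\to1$ as $T\to\infty$, and Lemma \ref{sharp} gives $Tu_*(T)\le t_c$. Letting $L\to\infty$, we obtain $\limsup_{T\to\infty}Tu_*(T)\le1/(2D\kappa)$. This proves \textbf{SQ4}, and completes the proof of Theorem \ref{asym}. \qed

\section{Proof of Corollary \ref{fiber} and Theorem \ref{site}}

\subsection{Proof of Corollary \ref{fiber}}

Let $t_*=1/(2D\kappa)$ and $\epsilon\in(0,1)$. Choose $T_0$ such that $|Tu_*(T)-t_*|<\epsilon t_*$ for $T\ge T_0$. Let $u$ be so small that $u<1/(D(2T_0+1))$ and $t_*/u\ge T_0$. By Theorem \ref{asym}, there is no percolation when $T\le T_0$, nor when $T_0\le T\le(1-\epsilon)t_*/u$. There is percolation when $T\ge(1+\epsilon)t_*/u$. Hence $|uT_*^\pm(u)-t_*|\le\epsilon t_*$. \qed

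\subsection{Proof of Theorem \ref{site}}

Let $N$ be large. Choose $y_1,\dots,y_N$ independently and uniformly from a finite subset of $\Gamma$. Consider a word of length at most $24$ in the letters $S\cup\{e\}\cup\{y_i^{\pm1}\}$, in which some index $i$ occurs exactly once. Given the other letters, the word equals $e$ for at most one value of $y_i$. So if the finite subset is large enough, we can fix the $y_i$ so that no such word equals $e$.

Let $U=S\cup\{e\}\cup\{y_i^{\pm1}:i\le N\}$, so $|U|\asymp N$. Take
\[
\X=\Gamma,\qquad m=1/|U|,\qquad h=1,\qquad A(x,y)=\mathbf 1\{x^{-1}y\in U\}.
\]
Then (H1) holds with $\lambda=L=1$ and no error.

For $k\le24$, a word of length $k$ equal to $e$ involves at most $k/2$ indices. So there are at most $CN^{k/2}$ such words. By Cauchy--Schwarz, it follows that $\sup A^k\le CN^{1-k/2}$ for even $k\le24$, and that
\[
\sup A^3\le(\sup A^2\cdot\sup A^4)^{1/2}\le CN^{-1/2}.
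\]
Since $S\subset U$, \eqref{nash} with $d'=24$ gives $\|f\|_2^2\le CN(r\En_A(f)+r^{-12}\|f\|_1^2)$. By Lemma \ref{check} with $k=24$, Proposition \ref{MF} applies for large $N$, say with $\epsilon=1/2$.

The occupied sites of $\omega_t$ form Bernoulli site percolation with $p=1-e^{-t/|U|}$ on the Cayley graph generated by $U\setminus\{e\}$. By Lemma \ref{sharp}, $t_c$ corresponds to $p_c$. For $x\ne y$ we have $P_p[x\leftrightarrow y]=p^2\tau_t(x,y)$. So the mean cluster size is of order $(p_c-p)^{-1}$ as $p\uparrow p_c$, and the triangle sum is at most $|U|^2\tau_t^3(e,e)\le|U|^2$ for all $p<p_c$. Connection probabilities are left-continuous in $p$. By monotone convergence, the same bound holds at $p_c$. \qed

\end{document}
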